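# Planar graphs have straight-line drawings with polynomial angular resolution

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every planar graph of maximum degree d has a crossing-free straight-line drawing in which all angles are at least d^{-C}, where C is an absolute constant. It also has one that uses only d^{O(1)} slopes. The best previous bounds were exponential in d for both problems. The proof modifies the circle packing equations so that their solutions satisfy a polynomial ring lemma.

## 1. Introduction

All drawings in this paper are crossing-free and have straight edges. The *angular resolution* of a drawing is the least angle between two edges at a common vertex. Eppstein [1] showed that hyperbolic drawings of triangulations with well-separated vertices have angular resolution exponentially small in the number of vertices. He contrasted this with Euclidean drawings, where the resolution can be bounded in terms of the maximum degree d alone. Whether that bound can be made polynomial has been open since the 1990s.

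The best previous results are these.

- Malitz and Papakostas [2] used circle packing to obtain angular resolution 2^{-O(d)}.
- Garg and Tamassia [3] found graphs that force resolution O((log d)^{1/2}/d^{3/2}). Miyata [4] improved this to O((log d)^ε/d^{3/2}). Polynomial lower bounds were known for special classes, such as outerplanar and series-parallel graphs; see [4].
- Keszegh, Pach and Pálvölgyi [5] proved that 2^{O(d)} edge slopes suffice and that 3d−6 may be needed. Their upper bound is still the one recorded in [6].

Call a drawing *Q-good* if all angles of its bounded faces are at least 1/Q and any two edges with a common end have length ratio at most Q.

**Theorem 1.** There is an absolute constant C such that every plane triangulation of maximum degree d has a d^C-good drawing.

**Corollary 2.** Every planar graph of maximum degree d ≥ 2 has drawings of angular resolution d^{-O(1)}, in both the Euclidean and the hyperbolic plane. It also has a Euclidean drawing with d^{O(1)} slopes.

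Thus the worst-case angular resolution is d^{-Θ(1)}, and the worst-case planar slope number is d^{Θ(1)}. Our exponent is very large, and the proof gives no efficient algorithm.

*Proof of the corollary.* Adding vertices and edges triangulates the graph with maximum degree O(d) [5, §2]. Take a Q-good drawing from Theorem 1. For the hyperbolic statement, place a small copy of it at the centre of the Klein model.

For slopes we round as in [5]. Let m_v be the length of the shortest edge at v, and let g_v be the largest power of 2 not exceeding m_v/(100Q²). Move v to the nearest point of g_vℤ². Every face keeps its orientation. Every edge uv becomes min(g_u,g_v) times an integer vector of length O(Q³). ∎

**Idea of the proof.** In a circle packing, the neighbours of a large disk can shrink geometrically, so the ring lemma of Rodin and Sullivan [7] has an exponential constant. We let edges be shorter than the sum of the radii of their ends. A large vertex pulls its very small neighbours inward, so that its link forms a slot with nearly vertical sides. Secondary shortenings keep the disks on the rim from opening the slot. A Cantor-set count then shows that a slot with d edges is too narrow for the disks it must contain. Hence very small neighbours do not occur.

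**Conventions.** We may assume that d is a sufficiently large upper bound on the degree. "Poly" means d^{O(1)} with an absolute exponent. G is a triangulation with outer triangle abc, and "face" means bounded face. The *link* of a vertex is the cycle formed by its neighbours, or the path if the vertex is outer.

## 2. Reduction to two propositions

There are P = poly and an absolute constant γ with the following properties.

**Proposition A.** Suppose every separating triangle of G contains two outer vertices. Then G can be drawn with any prescribed outer triangle Δ so that:

1. faces with no outer vertex have all angles at least 1/P;
2. in a face with exactly one outer vertex, the other two angles lie in [1/P, π−1/P];
3. if all angles of Δ are at least α, the drawing is (P/α)^{O(1)}-good.

**Proposition B.** Suppose G has no separating triangle. Give the edges e of the link of a weights μ_e ≥ 1/d with sum 1. Then G−a has a P-good drawing in [0,1]×[−P,0] with b=(0,0) and c=(1,0), such that the link of a is the x-monotone lower boundary and each e has horizontal length at least μ_e^γ.

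*Proof of Theorem 1.* **Step 1.** Suppose that all separating triangles contain a. Delete their interiors. Weight each remaining link edge yy′ by the fraction of the original faces at a that lie in ayy′, and apply Proposition B. Draw the contents of each ayy′ recursively. Attach them by the map

(ξ,η) ↦ y + ξ(y′−y) + (0,λη),

where λ is the horizontal length of yy′.

The recursion has depth at most d. Along any branch, the weights multiply to at least 1/d, so the scale factors multiply to at least d^{-γ}. The shears add. We obtain a poly-good drawing of G−a in [0,1]×[−poly,0] whose link edges have horizontal length at least d^{-γ}.

**Step 2.** In general, draw abc as an equilateral triangle and process it as follows.

To process a drawn triangle T, delete the interiors of the separating triangles inside T that contain at most one vertex of T. Draw the rest by Proposition A. Process each nonempty face that has no vertex of T.

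Now let ayy′ be a nonempty face whose only vertex in T is a. Inside it, delete the interiors of the separating triangles that avoid a. Draw the rest by Step 1, with the edges to a as downward rays, and apply the projective map

(ξ,−t) ↦ ((1−ξ)y + ξy′ + νta)/(1+νt), where ν = |yy′|/|ya|.

By A(2), this map is poly-bi-Lipschitz up to scale on the box from Step 1, whatever the shape of T. Process the resulting nonempty faces. None of them contains a.

Every processed triangle therefore has angles at least 1/poly, with an exponent independent of the recursion depth. By A(3), every piece is poly-good. Along a chain of nested pieces, a vertex is an outer vertex at most three times. So the edges at any vertex also have polynomially bounded length ratios. ∎

## 3. The equations

Fix the constants

κ = 10^{-6}, M = 10/κ, p = ⌈5 log₂M⌉, N = d^{2p+10}.

Let χ be 0 on (−∞,½], 1 on [1,∞), and linear in between. We treat two settings together.

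- **(A)** G is as in Proposition A. The outer radii r_a, r_b, r_c are prescribed, and the least is 1.
- **(B)** G is as in Proposition B and has at least five vertices. We put r_a = N^{1000} and r_b = r_c = β := 1/(100d).

### Lengths

Each vertex v has a radius r_v > 0 and *owns* some *profiles*, which are nonnegative functions on its neighbours. Let δ(v,·) be their sum, and put

ℓ_{uv} = r_u + r_v − δ(u,v) − δ(v,u).

In a face uyw, the *corner radius* at y is s_y = (ℓ_{yu}+ℓ_{yw}−ℓ_{uw})/2. The triangle inequalities say that all corner radii are positive. The three circles with these radii are mutually tangent, so the side opposite y is at distance at least s_y from y. The angle at y satisfies

tan²(θ_y/2) = s_u s_w/(s_y(s_y+s_u+s_w)),  sin²(θ_y/2) = s_u s_w/(ℓ_{yu}ℓ_{yw}).  (1)

If u owns the profile f, its *drop at y* in this face is f(y)−f(w). Then

s_y = r_y − ½(δ(y,u)+δ(y,w)) − ½(sum of the drops at y).  (2)

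The *width* of the edge yw in the link of u is λ = 2√(s_y s_w).

### Levels

Each profile belongs to a level j. We use levels j ≥ 1, and in setting (B) also level 0. Levels beyond a large J, chosen later, have no profiles.

**When we discuss level j, lengths are measured in units of N^{-2000j}, and all terms refer to that level.** Smaller indices are *coarser*. Put τ = N^{-202}. A vertex is a *giant* if its radius exceeds N^{200}.

Properly colour G with residues mod 6. At level j ≥ 1, put A(v) = χ(r_v/N^{1000}) if v has colour j, and A(v) = 0 otherwise. At level 0, put A(a) = 1 and A = 0 elsewhere. Call v *active* if A(v) > 0. Active vertices are pairwise nonadjacent giants.

A *step* y→w is a directed edge in the link of a profile's owner. It has a parameter ω, equal to 1/N unless stated otherwise. If t is the drop at y along the step, put

φ = ω²/min(N^{200}, r_y+r_w),  cap = 2(min(r_y, s_y+t/2) − φ)₊.

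The step is *tight* if t = cap.

### Pools

At each level, each vertex v owns a profile f_v called its *pool*. It is required to satisfy

f_v(y) = max (g(y₀) − sum of cap along the path),

where the maximum is over all paths y₀→…→y in the link of v, including the trivial path. For j ≥ 1,

g(y) = σA(v)(1−χ(r_y/τ)).

Here σ∈[0,1] is a homotopy parameter. A *source* is a vertex with g > 0. For j ≥ 1, every link edge e has the *threshold* Λ_e = N^{-1/2}.

At level 0, call one link edge e* of a with maximum weight *heavy*, and the others *light*. In the pool of a, use ω_{e*} = 1/N and ω_e = c₀βμ_e^p for light e. The small absolute constant c₀ is chosen in §7. Let ω̄_y be the largest ω_e at y, and put

g(y) = σ·max(1−χ(r_y/(2ω̄_y)), ½·[y∈e*]),  Λ_{yw} = (2/κ)max(ω̄_y, ω̄_w).

No edge is heavy at other levels. At every level,

4ω_e < Λ_e/2, 6d/N ≤ κΛ_e, and a source on e has radius at most κΛ_e unless it lies on the heavy edge.  (3)

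### Walls

At each level, for each face with its vertices labelled v, z, x, the vertex z owns a *wall* with *parent* v that *starts* at x.

Let x=y₀, y₁,…,y_n be the path in the link of z that leads away from v. It stops just before v, or at the end of the link. The wall has unknown drops t_i on the steps y_i→y_{i+1}. Its value is Σ_{k≥i}t_k at y_i and zero elsewhere. Its *orientation* is the sense in which the path turns around z.

With s_x and λ = λ_{zx} taken in the face vzx, its budget is

h = σA(v)·[ (r_z/100)·χ(8s_x/r_z)·χ(λ/Λ_{zx})·(1−χ(r_z/100)) + 20·χ(r_z/N^{1000})·χ(s_x)·(1−χ(r_x/τ)) ],

except that h = 0 if zx is heavy. At most one summand is nonzero. The wall is *short* if the first is nonzero and *long* if the second is. We require

t_i = min( cap_i, (h − Σ_{k<i}(t_k)₊ − Σ_{k≤i}π_k)₊ ),

where the *penalty* is

π_i = (r_{y_i}−h)₊ + N^{302} Σ χ(r_{z′}/r_z)(t′)₊.

The last sum runs over steps leaving y_i in walls of the same level and the opposite orientation, with owner z′ and drop t′. A wall that contributes a positive term is a *rival* at y_i.

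### Solutions

A *solution* is a choice of inner radii and profiles that satisfies these equations, has positive corner radii, and has angle sum 2π at every inner vertex.

A solution gives a drawing of G. Indeed, the developing map preserves the orientation of every face and maps the boundary to a triangle, so it is injective by a degree count.

A wall *tilts* y_i if t_i > 0, and it *exists* if it tilts some vertex. Every solution has the following properties.

**F1.** Every step has t ≤ cap. If t > 0, then r_y > τ, s_y ≥ φ ≥ τ and t ≤ 2r_y.

**F2.** If f_v(y) > g(y), then a tight step of f_v enters y.

**F3.** If a wall tilts y_i, then its earlier steps are tight and y₀,…,y_i have radii below 2h ≤ 40. For a short wall, 2h ≤ min(2, r_z/50). In the face where an existing wall starts, s_x ≥ r_x.

**F4.** An active vertex owns no existing wall. The profiles of a vertex at this level and all finer levels sum to at most 50d. The finer ones alone sum to less than N^{-1999}. We suppress errors below N^{-500} in estimates that have room for them.

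**F5.** A non-giant y owns no nonzero coarser profile. By F1, it has no positive coarser drop except where a wall starts. Hence s_y ≥ r_y−100d in every face. Also, coarser profiles take equal values at consecutive non-giants of a link.

**F6.** Let y→w be a tight step between non-giants, with owner u. Suppose that no wall tilts u and no other profile of u at this level varies along yw. (This always holds for the pool of an active vertex.) Then λ ≤ 4ω.

To see F6, note that tightness gives s_y ≤ φ or r_y−t/2 ≤ φ. In either case (2) gives s_y ≤ 2φ, while s_w ≤ r_y+r_w.

## 4. Structure and existence of solutions

A *spoke* is an edge with exactly one giant end. A *run* of a giant is a maximal stretch of non-giants in its link. A *junction* is a face with exactly two giants. For j ≥ 1, runs end at junctions.

A junction is *bent* if, in that face, a wall of some coarser level has drop greater than N^{-300} (in its own units) at one of the giants. The other giant then owns that wall. Other junctions are *straight*. The *angle* of a junction is its angle at the non-giant.

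**Lemma 3.** At every level of a solution:

(a) No run has two bent ends.

(b) Let r_o ≤ N. Call a vertex *near* if it is joined to o by a path of length at most N. Any two spokes at near vertices belong to one run, or to two runs that meet at a bent junction. A junction containing o is bent and has angle in [N^{-2}, π−1/(20d)].

(c) An existing long wall starts at a bent junction. In particular, a run carries at most one.

(d) If a wall tilts a neighbour y of an active vertex v, then it is short, has parent v and starts at y.

(e) Suppose z owns an existing short wall with parent v that starts at x. Then f_v(z) > f_v(x). The other edge at z in the link of v is heavy or carries a tight step entering z. Moreover, z owns no other existing wall, and no wall tilts z.

By (a) and (b), if a giant v has a near neighbour, then at most one other giant has one. That giant is adjacent to v, and we call it the *partner* of v.

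*Proof.* We use induction on the level. At level 0 there are no coarser profiles, so each inner vertex y has a disk of radius r_y−100d inside abc. Hence r_y ≤ 101d, a is the only giant, and (a)–(c) are trivial.

A vertex can own existing short walls at only one level. So, by (e) at coarser levels, the coarser profiles of y sum to at most r_y/50. Consequently, edges at giants are longer than 0.9N^{200}. By F1 and F3, all corner radii at giants exceed N. Since pools are bounded by 1, F5 now gives:

a tight pool step starts at a vertex of radius at most N.  (4)

**Proof of (a).** Suppose a run of m has two bent ends, caused by walls of levels i′ ≤ i.

Suppose first that m is not a giant at level i. Then i′ = i. At each end, m either owns a short wall or is tilted. By (e), it is tilted at both ends. The two walls have opposite orientations, so the penalty forces the one with the larger owner to have drop zero at m. This is a contradiction.

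Suppose instead that m is a giant at level i. Then m owns the level-i wall, which is long and starts at a bent end of the enclosing level-i run. If i′ < i, our other bent face is a second bent end of that run. If i′ = i, that run carries a second long wall. Both are impossible by induction.

**Proof of (b).** We first estimate the angle of a junction uvx, where x is the non-giant.

If the junction is straight, coarser pools have no positive drop at u or v, since they attain their maximum at x. Hence

s_u ≥ 0.9r_u, s_v ≥ 0.9r_v, s_x ≤ r_x + 100d + N^{-90}min(r_u,r_v).

For r_x ≤ N^{113}, (1) shows that the angle exceeds π−N^{-40}.

If the junction is bent, with u tilted, work in the units of the tilting wall. Then r_u < 40, s_u ≥ N^{-2}/41, s_x ≤ 41 and s_v ≥ s_u+s_x. So the angle is at least N^{-2}.

We also obtain, for j ≥ 1:

a run of v omits at least two neighbours of v, provided that r_v ≥ N^{1000} or all radii in the run are at most N^{113}.  (5)

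This is clear if v is outer. If v is inner, the faces along the run and a straight end have total angle o(1) at v. By (a), at most one other face would remain, so the angle sum could not be 2π.

The spokes form cyclic sequences, called *tracks*, in which consecutive spokes share a face. For N ≤ R ≤ N^{120}, let D_R be the open disk of radius R about o. Let K be the set of vertices joined to o by paths in D_R. It contains no giant. Since K is connected, the edges leaving D_R from K cut the boundary circle into arcs, one for each face that has a vertex in K and a vertex outside D_R. We measure arcs by angle, so they sum to 2π.

The *R-part* of a spoke at a near vertex is the maximal stretch of its track around it whose non-giant ends lie in D_R. Distinct R-parts meet no common face. A junction of angle θ within distance N^{-8}R of o contributes an arc of at least θ−N^{-7}. By F5, a non-giant y ≠ o has r_y ≤ |oy|+100d.

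*Choosing a core.* Fix two spokes at near vertices. Each of their N^{111}-parts contains at most two straight junctions, since three would contribute more than 2π on the circle of radius N^{120}. By (a), each contains at most five junctions.

So there is ρ = N^{10k+1}, with 0 ≤ k ≤ 10, such that none of these junctions lies at distance in (ρ, N^{10}ρ] from o. Call the closed disk of radius ρ the *core*. Each run met by either N^{9}ρ-part contains a core vertex.

Neither N^9ρ-part is an entire track. Otherwise it has at least three junctions by (5), and two of them are straight by (a). Its arcs would then sum to at least 2π+N^{-2}−O(N^{-7}).

*Each part takes half the circle.* For a run of v, use coordinates with origin o, with *height* measured in the direction from v to o. By F5 there is a number ρ_v such that |vy| = ρ_v+r_y±100d along the run, and s_v ≥ ρ_v−100d in its faces. Compare with a core vertex of the run. Within distance N^9ρ of o, each run vertex y has height at least r_y−3ρ, and each point of a run edge has height at least −3ρ.

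For N^8ρ ≤ R ≤ N^9ρ, an R-part ends on each side with a run edge that crosses the circle. The arcs from a core spoke of that run to this crossing sum to at least π/2−N^{-7}. So the arcs of the part sum to at least

π + (sum of its junction angles) − O(N^{-7}).  (6)

*One part takes more.* Follow the run edges of the first track forward to the first point Q₀ of height R₀ = N^8ρ. The vertices passed before Q₀ have radius at most 2R₀. By (1), an edge from such a vertex to one of radius above 16R₀ reaches height R₀ within distance 3R₀. Since the track does not close up, Q₀ exists, and R := |oQ₀| lies in [R₀, 6dR₀].

Let Q be the first crossing of this circle. Within its run, Q lies between a core vertex and either Q₀ or another core vertex. The horizontal coordinate is monotone along the run, up to an error less than ρ. Hence Q has height at least R₀/2. For this R, the bound (6) for the first part increases by 1/(12d).

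The arcs sum to 2π, so the two R-parts coincide, and the junction angles in this part sum to at most π−1/(20d). It therefore has no straight junction, and by (a) it has at most one junction. This proves the first assertion. For the second, take the two spokes of the given junction.

**Proof of (c).** The starting face is a junction whose non-giant has radius less than τ. Apply (b) and (a).

**Proof of (d).** By F3, the start of the wall is near y. Active vertices are nonadjacent, so (b) shows that the parent is v. The owner z is a non-giant or the partner of v. In setting (A), the two giants of a bent junction are not both outer. So in either setting vzy is not a separating triangle. Hence y is the first or last vertex of the wall. The last vertex is never tilted, and the first vertex of a long wall is too small to be tilted.

**Proof of (e).** We have r_x < r_z/50 and s_x > r_z/16. By (2), there is a substantial drop at z in the face vzx, and it can only come from f_v. So f_v(z) > f_v(x).

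Also λ_{zx} > Λ_{zx}/2, which gives r_z > Λ_{zx}/4. Unless z lies on the heavy edge, it is not a source, so a tight step enters it. By F6 and (4), that step has width at most 4ω and lies on the other link edge. In either case no wall starts in the face over that other edge.

By (b), every existing wall of z has parent v, so z owns only one. By (d), z is not tilted. ∎

It follows that δ(y,·) ≤ r_y/50, and that

0.98(r_u+r_v) ≤ ℓ_{uv} ≤ r_u+r_v,  s_y ≥ N^{-203}r_y.  (7)

For the last bound, consider the coarsest level with a positive drop at the corner, if there is one. Either a wall starts there and s_y ≥ r_y, or s_y ≥ max(τ, 0.98r_y−100d).

**Lemma 4.** For J large, there is a solution with σ = 1. In setting (A), its outer edges have lengths r_u+r_v and its inner radii are at most 2.

*Proof.* We first bound all solutions, uniformly in σ and J.

In (A), a wall owned by an outer vertex vanishes at the other outer vertices. So does a pool: otherwise F2, (4) and Lemma 3(b) would give a bent junction with two outer giants. So the outer edges have the stated lengths.

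In the original units, all corner radii in (A) differ from the radii by less than N^{-1998}. Each inner disk, slightly shrunk, therefore lies in the interstice of the three outer disks. Hence inner radii are at most 2. In (B) they are at most 101d, as seen above.

Let vy be an edge. At each level j ≥ 1 where r_v ≥ N^{1000} and r_y ≤ 1, the run containing y has a straight end. By Lemma 3(b), v then has a neighbour with radius in (N, N^{200}]. Different levels give different neighbours, so there are at most d such levels. Since G is connected, all radii have a positive lower bound depending only on G and the outer radii. Choose J so that every vertex is a giant at all levels beyond J.

Now consider the continuous map that sends the unknowns (inner log-radii, pool values and wall drops) to the angle defects and the differences between the two sides of the profile equations. It is defined on the open set where all corner radii are positive. By the bounds above and (7), its zeros for all σ∈[0,1] lie in one compact subset. Its Brouwer degree is therefore independent of σ.

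At σ = 0 the right sides of the profile equations vanish identically, and we are left with the circle packing equations. These have a unique solution for given boundary radii [8]. Their Jacobian in the log-radii is, up to sign, a Dirichlet Laplacian with positive weights, so it is nonsingular. The degree is ±1, and a solution exists at σ = 1. ∎

## 5. The geometry of a pool

Fix such a solution, a level, a vertex v with A(v) = 1, and a run of v. Write f = f_v. We assume:

**(H)** If the run has a bent end, the non-giant of that junction has radius at most τ/2.

By (5) and the hypothesis on separating triangles, the partner is adjacent to no other vertex of the run. So a run vertex with radius in (τ, N] has no giant neighbour except v.

Send v to infinity by a projective map. Since r_v ≥ N^{1000}, this can be done while changing distances within N^{203} of the run by less than N^{-500}. The spokes of v become downward vertical rays. In coordinates X, Y, the width of a run edge is its horizontal length, and we may normalise so that

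Y(y) = r_y − f(y).

Let y be a run vertex with r_y ≥ τ. In any face where neither f nor a step of a wall has positive drop at y,

s_y ≥ max(0.9r_y, r_y−2).  (8)

Indeed, the wall owned by y is at most min(1, r_y/100), and by Lemma 3(b) another pool can affect y only if r_y > N.

Call y *open to the left* if it is not tilted and f does not drop from y to its left neighbour. Then only edges incident with y meet the left half-disk about y of the radius in (8). An *anchor facing left* is an untilted vertex entered by a tight step of f from the left. It is open to the left. The same terms apply to the right.

A *gap* is a run edge e of width at least Λ_e. A run edge is *admissible* if it is not heavy, f is positive at both its ends, and either it carries a tight step or both ends have radius at most N.

**Lemma 5.** Let u be an anchor facing left. Let e = zq be a gap of width λ to the left of u, with right end q. Suppose that all edges from e to u are admissible and that Λ_e ≤ r_u. Then

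X(u) − X(q) > κ·min(λ, r_u).

*Proof.* Put m = min(λ, r_u), and suppose that D := X(u)−X(q) ≤ κm. By F6, e carries no tight step, so q ≠ u. The spoke of q avoids the half-disk of u, so Y(q) ≤ Y(u)−m/10. Let

Z = {X(u)−m/10 ≤ X < X(u), Y < Y(u)}.

The top of Z lies in the half-disk of u, and its right side is the spoke of u. Hence:

(∗) An edge not incident with u can leave Z only through its left side.

Consider the wall owned by z with parent v that starts at q = y₀. Put s = r_q−t₀/2. We claim that s ≤ 2κm.

This is clear if r_q ≤ 2κm. Otherwise q is not a source, so a tight step enters it from the right. The horizontal segment from q to the spoke of u must leave the star of q. By (8), it does so in a face where a wall tilts q. By Lemma 3(d), this is our wall. So in this case the edge zy₁ passes within κm of q, and s is the corner radius at q in zqy₁. The claim follows.

In both cases r_q < r_z/50 and r_z ≥ λ/2. Hence the left link edge at z is heavy or carries a tight step entering z. It follows that z is inner, is not tilted, and owns no other existing wall. Also z is not adjacent to u, since vzu would be a separating triangle.

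Let ℓ = |zq|, and let θ be the angle between the upward direction and the direction from z to q. Then λ = ℓ sin θ.

**Case 1: θ ≥ 2π/3.** By (2), the corner radii of z in faces not containing v are at least ℓ−s. The point Q = (X(u), Y(q)+m/10) lies on the spoke of u. The direction from z to Q points into one of those faces, and

|zQ|² ≤ ℓ² + 2ℓD − ℓm/10 + D² + m²/100 ≤ ℓ² − ℓm/12.

So |zQ| ≤ ℓ−m/24 < ℓ−s, and Q lies in the open star of z. This is a contradiction.

**Case 2: θ < 2π/3.** In the face vzq we have s_q = ℓ(1+cos θ)/2 ≥ r_z/5. Also s_q ≤ r_q+½, so r_z ≤ 3. Our wall therefore has its full budget h = r_z/100.

Let k be the first index at which the step is not tight, the penalty is positive, or the wall's path ends. By F6 and (1), the steps before k subtend a total angle at most 5d/(Nr_z) ≤ κm/ℓ at z. So y_k lies to the right of z, and is not the last vertex of the path.

For 1 ≤ i < n, the vertex y_i is not adjacent to v, so it owns no existing wall. Hence

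|zy_i| − ℓ = r_{y_i} − r_q + Σ_{l<i}t_l ≥ r_{y_i} + ½Σ_{l<i}t_l − s.  (9)

Since θ < 2π/3, an edge from z that passes within 3κm of q enters Z.

*Suppose there is no rival at y_k.* Then either r_{y_k} > h, or t_k = h−Σ_{l<k}t_l ≤ 2r_{y_k}. If k ≥ 1, (9) gives |zy_k| ≥ ℓ+h/2−s.

If k = 0, then r_q > 2κm, so zy₁ passes within κm of q. Moreover t₀ = h, since r_q > h would give s ≥ h/2. So (9) gives the same lower bound for |zy₁|.

In either case, an edge from z of length at least 1.0025ℓ passes within κm of q. Its horizontal length is at least 1.0025(λ−2κm) > λ+D. This contradicts (∗).

*Suppose there is a rival at y_k, with owner z′.* By (9) and (∗), y_k lies in Z and X(y_k) ≥ X(q)−3κm. Our wall turns counterclockwise, so the rival turns clockwise. Its parent is v by Lemma 3(b).

If the rival is long, then z′ is the partner, and the bent junction is at the right end of the run. By the bounds on the junction angle, the edge y_kz′ heads to the right and reaches the line X = X(u). This contradicts (∗).

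If the rival is short, it starts on the left link edge e′ of z′, which has width greater than Λ_{e′}/2. So z′ ≠ u. Its steps before y_k are tight, so F6 and (3) show that y_k lies to the left of z′. By (∗), z′ lies in Z, within horizontal distance 4κm of u. By Lemma 3(e), z′ is an anchor facing right, and r_{z′} > r_z/2 ≥ m/4. Its half-disk therefore meets the spoke of u, a contradiction. ∎

**Lemma 6.** Let u be an anchor. Let I be an interval of X-values of length L ≤ r_u that has X(u) as an endpoint and lies on the side u faces. Suppose I is covered by a set E of admissible edges. Then

L ≤ M⁴·(2Σ_{e∈E}Λ_e^{1/p})^p.

*Proof.* Put mass Λ_e^{1/p} at the X-coordinate of each end of each e∈E. We show that I contains mass at least (L/M⁴)^{1/p}. We prove the same for every subinterval of I of this form, by induction on the number of run vertices in it.

Every edge meeting the interior of I has an end in I. So we are done if the thresholds of these edges sum to at least L/M⁴. Assume that they do not.

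Measure positions by distance from X(u). The non-gaps have total width at most L/M⁴. By Lemma 5, a gap starting at position x ≤ L/M has width less than x/κ. Hence, for each ξ∈{L/M⁴, L/M²}, the gaps starting in [ξ, Mξ] have total width at least Mξ/2.

Consider one of these gaps, of width λ. Its larger end has radius at least λ/2 and is not a source. By F2, F6 and Lemma 3(d), that end is an anchor facing away from the gap. Give it the interval of length κλ/2 on the side it faces. This interval lies in [ξ/2, M²ξ/5]. These ranges are disjoint for the two values of ξ.

For each ξ, select gaps greedily by decreasing width so that their concentric triples are disjoint. The selected gaps carry at least a ninth of the total width. Their anchor intervals are disjoint and have total length at least κMξ/36 ≥ L/M⁵.

By induction and subadditivity of x^{1/p}, the interval I contains mass at least

2(L/M⁹)^{1/p} ≥ (L/M⁴)^{1/p}. ∎

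## 6. A polynomial ring lemma

**Lemma 7.** In the original units, every edge vy satisfies r_y ≥ N^{-26000}·min(r_v, 1).

*Proof.* Otherwise there is j ≥ 1 such that A(v) = 1 and r_y ≤ τ/2 at both levels j and j+6.

**Choosing the level.** We claim that the run of v containing y satisfies (H) at one of these levels. Suppose (H) fails at level j. Then the non-giant of its bent junction is a giant at level j+1.

For i ≥ j, a bent end of the level-(i+1) run of y arises in one of two ways. It is a bent end of the level-i run, or it is caused by a long wall of v that starts at such an end. For i = j, the first is excluded by the previous paragraph and the second by F4. By induction, no finer run of y has a bent end. So (H) holds at level j+6.

Work at a level where (H) holds.

**Finding an anchor.** The run has a straight end, whose non-giant has radius above N. Walk from y toward it, and stop at the first vertex u with r_u ≥ 1/(10d). Since f(y) = 1, F1 gives f(u) ≥ 0.8. If a wall tilts u, replace u by the owner of that wall. By F2 and Lemma 3(d,e), u is now an anchor with r_u ≥ 1/(10d) and f(u) ≥ 0.8. Say it faces left.

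Its half-disk contains a horizontal segment S of length 1/(20d) that ends on the line X = X(u) at height min(r_u,3)−f(u). All run vertices have height at least −1.

Walk left from u to the first other vertex u′ with one of these properties:

1. r_{u′} ≥ 10;
2. f drops by at least 1/(2d) from u′ to its left neighbour;
3. u′ is the last vertex of the run.

Throughout this walk f ≥ 0.3. Put L = 1/(1000d). We claim that admissible edges cover [X(u)−L, X(u)].

*Suppose r_{u′} > N.* By (4), the right neighbour q of u′ is not u, so r_q < 10. By (1), the edge from q to u′ points upward to within O(N^{-1/2}). Neither this edge nor the spoke of q crosses S. Hence X(u)−X(q) ≥ L, which proves the claim.

*Suppose r_{u′} ≤ N and property 1 or 2 holds.* Under property 1, all corner radii at u′ are at least r_{u′}−3. Under property 2, u′ is an anchor facing right with radius at least 1/(4d), by F2 and Lemma 3(d,e). If X(u)−X(u′) < L, the half-disk of the lower of u and u′ would meet the spoke of the other. So the claim holds.

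*Suppose only property 3 holds.* By Lemma 3(b) and (H), u′ lies in a bent junction and r_{u′} ≤ τ/2. So u′ lies at least 1/(11d) below S.

The corner radius at u′ in this junction is at least 1. This follows from the coarse drop in (2), unless a coarser wall starts there, in which case it follows from that wall's budget. The partner z has radius above N^{1000}. Hence the long wall of z starting at u′ has budget 20.

Let k be the first index of this wall with a non-tight step or a positive penalty. It occurs within the run of z, since the other end of that run is straight and so has a vertex of radius above N. By Lemma 3(b,c), there is no rival. As in (9), the edge zy_k passes within 6d/N of u′ and continues for length at least 9. It is not incident with u.

This edge leans to the right of the upward vertical by the junction angle θ ≤ π−1/(20d). Beyond u′ it rises by more than 4 if θ ≤ π/6, and otherwise it advances to the right by more than 2L. If X(u)−X(u′) < L, it would cross S or the spoke of u. This proves the claim.

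Lemma 6 now gives

1/(1000d) ≤ M⁴(2d)^p N^{-1/2} = O(d^{-5}),

which is false for large d. ∎

## 7. Proofs of the propositions

**Proposition A.** Take as outer radii the corner radii of Δ, scaled so that the least is 1. Lemma 4 gives a drawing with outer triangle Δ.

By Lemmas 4 and 7, adjacent inner vertices have polynomially comparable radii. Inner neighbours of outer vertices have radii in [1/poly, 2]. By (7), and since s_y is at most either side at y, each corner radius is polynomially comparable to the radius of its vertex. Now (1) gives statements 1 and 2. If Δ has angles at least α, the outer radii are O(α^{-2}), and statement 3 follows. ∎

**Proposition B.** A triangle is trivial. For K₄, put the inner vertex at (μ_e, −1), where e is the link edge at b.

Otherwise take a solution in setting (B), and use §5 at level 0 with v = a. Let W = X(c)−X(b) ≤ 2β, and let μ* be the weight of the heavy edge.

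*The pool is positive, and W ≥ 0.9β.* Every link vertex y with r_y ≥ 2ω̄_y has a link neighbour at which f is at least f(y). If y is not tilted, it is open on that side. An inner such vertex therefore has 0.9r_y ≤ W. A tilted vertex is smaller than the untilted owner of its wall. So all link vertices have radius at most 3β.

By F1, f varies by at most 6dβ = 0.06 along the link. It is at least ½ on e*, so it is positive everywhere.

The link edges at b and c are each heavy or carry a tight step entering b or c. Hence b and c are open toward each other, and W ≥ 0.9β.

*The light edges have small total width.* If b is not on e*, it is an anchor. Apply Lemma 6, with L the minimum of β and the horizontal distance from b to e*. We have

Σ_{e light} Λ_e^{1/p} ≤ 3(2c₀β/κ)^{1/p}(1−μ*).

For a small enough absolute c₀, this gives L ≤ β(1−μ*)/100. The same holds for c. So the heavy edge has width at least μ*W, and also at least 0.8β.

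*Every link vertex has r_y > ω̄_y.* Otherwise f(y) = 1, so f ≥ 0.94 on the whole link. The larger end z of e* has radius at least 0.4β, so g(z) = ½ < f(z). A tight step enters z, and by F6 it does not lie on e*. Thus z is an anchor facing b or c, at horizontal distance at most β/100 from it. The half-disk of the lower of these two vertices meets the spoke of the other, a contradiction.

*Each light edge is wide enough.* Let e = yw be light. By F1 and (8), the corner radii at y and w in the face ayw are at least 0.9ω_e²/(r_y+r_w). By (7), one of them is at least 0.49(r_y+r_w). Hence e has width at least ω_e. Since μ_e ≤ ½,

ω_e/W ≥ c₀μ_e^p/2 ≥ μ_e^γ

for a suitable absolute γ ≥ 1.

Finally, Lemma 7, (7) and (1) show that the drawing of G−a is poly-good. Its diameter is O(dβ), and bc has bounded slope. A bounded vertical shear and a scaling place b and c at (0,0) and (1,0). ∎

This completes the proof of Theorem 1.
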